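\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Heat Waves and a Spherical Shape Theorem\\ for the Stochastic Exchange Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the nonlinear heat equation $\partial_tu=D\Delta u^{1+\gamma}$, together with its free boundary, from the stochastic exchange model on $\Z^d$ and from the two Gaspard--Gilbert billiard kernels. The convergence holds in every dimension, at an algebraic rate, and from arbitrary deterministic initial energies, including point sources and vacuum. When a finite amount of energy is released into a lattice at zero temperature, the set of heated sites is almost surely a Euclidean ball of radius $c\,t^{1/(2+d\gamma)}$, up to an error of smaller polynomial order. The proof combines the spectral gap theorem of Carlen, Posta and T\'oth with a monotone construction of the dynamics and quantitative homogenization.
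\end{abstract}

\medskip
\leftline{\footnotesize\qquad Mathematics subject classification numbers: 60K35, 82C22, 35K65}
\leftline{\footnotesize\qquad Key Words: heat conduction, non-gradient system, free boundary, shape theorem}

\section{Introduction}

\subsection{The stochastic exchange model on the lattice}

In the stochastic exchange model, each site $x\in\Z^d$ carries an energy $\eta_x\ge0$. Two neighbors collide at rate $(\eta_x+\eta_y)^\gamma$ and split their total energy uniformly at random. Carlen, Posta and T\'oth \cite{CPT} proved that the mean-field version has a spectral gap uniform in the number of particles. That estimate was sought as a step towards the law of heat conduction. Here we derive this law, and we locate the front up to which heat has penetrated.

We work with a class of models that includes those computed from billiards. A site with energy $e$, next to a site with energy $e'$, lowers its energy to $w\in(0,e)$ at rate $q(e,e';w)\dd w$. The energy of the neighbor becomes $w'=s-w$, where $s=e+e'$. Put $Q(e,e';y)=\int_0^yq(e,e';w)\dd w$ for $0\le y\le e$. We assume the following, for some $\gamma\in(0,1]$ and $a\ge1$.
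\begin{itemize}
\item[(H1)] $q$ is homogeneous of degree $\gamma-1$, and $(ee')^{a-1}q(e,e';w)=(ww')^{a-1}q(w',w;e')$.
\item[(H2)] $q(e,e';w)\ge c\,s^{\gamma+1-2a}(ww')^{a-1}$ and $Q(e,e';e)\le Cs^\gamma$.
\item[(H3)] For each $y$, $Q(e,e';y)$ is nonincreasing in $e\ge y$ and in $e'$, while $Q(e,e';(s-y)_+)$ is nondecreasing in $e$ and in $e'\le y$.
\end{itemize}
The stochastic exchange model is the case $q=s^{\gamma-1}$, $a=1$. The two functions in (H3) are then $ys^{\gamma-1}$ and $s^\gamma(1-y/s)_+$, so all three conditions hold. In Section~\ref{BIL} we verify them for the billiard kernels, where $\gamma=1/2$.

Let $\mu_T$ be the product of Gamma laws with shape $a$ and scale $T$, the temperature. We write $E$ and $\|\cdot\|$ for the expectation and the $L^2$ norm under $\mu_1$. By (H1), the generator $\cL_b$ of the exchanges across a bond $b$ is reversible for every $\mu_T$. Let $\cE_b(f)=-E[f\cL_bf]$ be its Dirichlet form. The Green--Kubo conductivity at unit temperature is
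\begin{equation}\label{GK}
\kappa=\inf_f\ \sum_{i=1}^d\cE_{\{0,\be_i\}}\Big(\sum_xx_1\eta_x+\sum_xf^x\Big)\ ,
\end{equation}
where $f$ ranges over bounded local functions and $f^x$ is the translate of $f$ by $x$. We shall see that $0<\kappa<\infty$. Fourier's law, with conductivity $\kappa T^\gamma$ and energy density $u=aT$, is the equation
\begin{equation}\label{PME}
\partial_tu=D\Delta u^m\ ,\qquad m=1+\gamma\ ,\qquad D=\frac{\kappa}{ma^m}\ .
\end{equation}
Let $B_L(x)=\{y\in\Z^d:|y-x|_\infty\le L\}$ and $B_L=B_L(0)$. Denote the Wasserstein distances by $W_1,W_2$ and the Hausdorff distance by $d_H$. Our main results are the next two theorems.

\begin{thm}\label{MAIN1}
Let $d\ge1$ and assume (H1)--(H3). There is $\delta>0$ such that for all $t_*,p>0$ there is a constant $C$ with the following property. Let $N\ge1$, and let $\eta(0)$ be any configuration supported in $B_N$ with total energy $N^d$. Put
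$$\pi_t=N^{-d}\sum_x\eta_x(N^2t)\,\delta_{x/N}\ ,$$
and let $u$ solve \eqref{PME} on $\R^d$ with initial measure $\pi_0$. Then, with probability at least $1-CN^{-p}$,
$$W_1(\pi_t,u_t)\le N^{-\delta}\qquad\text{and}\qquad d_H(\supp\pi_t,\supp u_t)\le N^{-\delta}\qquad\text{for all }t\in[0,t_*]\ .$$
\end{thm}

Put $\beta=1/(2+d\gamma)$. The solution of \eqref{PME} with a unit point source is the Zel'dovich--Kompaneets--Barenblatt heat wave
$$\cU_t(z)=\Big(\frac{\beta\gamma}{2mDt}\big(r_*^2t^{2\beta}-|z|^2\big)_+\Big)^{1/\gamma}\ ,$$
where $r_*$ is fixed by $\int\cU_t=1$ and $|\cdot|$ is the Euclidean norm. Let $A(t)=\{x:\eta_x(t)>0\}$ be the set of heated sites.

\begin{thm}\label{MAIN2}
Let $d\ge1$ and assume (H1)--(H3). There is $\delta>0$ with the following property. Let $\eta(0)$ have finite support and total energy $\mathsf E>0$, and put $R=R(t)=(\mathsf E^\gamma t)^\beta$. Almost surely, for all large $t$,
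$$\{x\in\Z^d:|x|\le r_*R-R^{1-\delta}\}\ \subset\ A(t)\ \subset\ \{x\in\Z^d:|x|\le r_*R+R^{1-\delta}\}\ ,$$
and $W_1\big(\mathsf E^{-1}\sum_x\eta_x(t)\delta_{x/R}\,,\,\cU_1\big)\le R^{-\delta}$.
\end{thm}

Thus no energy at all runs ahead of the macroscopic front, and no cold site is left behind it. The assumption $\gamma>0$ is needed. For $\gamma=0$ the heated set of the stochastic exchange model is Richardson's growth model, which grows linearly and whose limit shape is not a ball in high dimension \cite{Ke}. We make no attempt to optimize $\delta$.

\subsection{Physical background and earlier work}

Gaspard and Gilbert \cite{GG08,GG09} proposed to derive Fourier's law for confined hard balls in two steps. First, a rare collision limit gives a jump process for the energies. Second, a hydrodynamic limit of this process gives a heat equation with conductivity proportional to $\sqrt T$. Theorem~\ref{MAIN1} carries out the second step. We do not consider the first.

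Spectral gaps were studied for this purpose by Grigo, Khanin and Sz\'asz \cite{GKS}, by Sasada \cite{S15}, and in \cite{CPT}. Sasada \cite{S16} analyzed the formula \eqref{GK} and showed that the billiard kernels are not of gradient type. Complementary variational principles for $\kappa$ are the subject of \cite{CVP}. The stochastic exchange model is also non-gradient when $0<\gamma<1$.

For gradient models of energy exchange, hydrodynamic limits were proved in \cite{SU,ES,FIS,FGHS}. Monotone couplings appear in \cite{ES,FGHS}, and (H3) is a continuous version of the attractiveness criterion of Gobron and Saada \cite{GS}. Varadhan's method \cite{Va,KL} for non-gradient systems does not apply directly here. The current has no exponential moments, and a point source has infinite entropy. Moreover, a hydrodynamic limit gives no information about very small energies, and these determine $A(t)$. The best known lattice growth model with a round limit shape is internal DLA \cite{LBG}, whose relation to a free boundary problem was established in \cite{GQ}.

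Our treatment of the current follows the subadditive approach to homogenization of Armstrong, Kuusi, Mourrat and Smart \cite{AS,AKM}. It was adapted to particle systems by Giunti, Gu and Mourrat \cite{GGM} and by Funaki, Gu and Wang \cite{FGW}. The latter obtained an algebraic rate in the hydrodynamic limit of non-gradient exclusion, for uniformly elliptic rates and smooth profiles near local equilibrium. In our setting the rates are degenerate and unbounded, and the theorem of \cite{CPT} takes the place of ellipticity. The other main ingredient is Theorem~\ref{COOL} below, which turns a bound on the average energy in a cube into a bound at a single site.

\section{The reduction}

Write $S_U=\sum_{x\in U}\eta_x$ and $\rho_U=S_U/|U|$. The constants $c,C$ may change from line to line, and we omit integer parts. Given a large parameter $L$, an event holds \emph{with high probability} (whp) if it fails with probability $O(L^{-p})$ for every $p$, uniformly over the allowed initial data. We write $X\lesssim Y$ for $X\le(\log L)^CY$. Neither notion changes if $L$ is replaced by a power of $L$, and we freely intersect polynomially many whp events.

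Our processes make polynomially many jumps. Hence a bound on the configuration that holds whp at each time of a polynomial interval holds whp at all of them. Indeed, with probability $1-O(L^{-p})$, a fine enough polynomial grid of times separates all the jumps. We also use the scaling implied by (H1): multiplying all energies by $M$ speeds up time by $M^\gamma$.

We construct all processes from the same randomness. Attach to each oriented bond a Poisson process of \emph{marks} $(t,\theta)\in(0,\infty)^2$ of unit intensity. At time $t$, the mark replaces the energies $(e,e')$ at the tail and the head of the bond by
\begin{equation}\label{MAP}
\Big(\sup\{y\le e:Q(e,e';y)\le\theta\}\ ,\ \ \inf\{y\ge e':Q(e,e';(s-y)_+)\le\theta\}\Big)\ .
\end{equation}
These two numbers add up to $s$, and the resulting jump rates are given by $q$. By (H3), the first set grows and the second shrinks when $e$ and $e'$ increase. Hence \emph{the marks preserve the pointwise order of configurations}. A positive energy never becomes zero, so $A(t)$ increases.

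By (H2), only marks with $\theta\le CM^\gamma$ act on energies bounded by $M$. Counting paths shows that a time-ordered chain of such marks starting at a given site travels a distance $R\ge C(1+M^\gamma t)$ in time $t$ with probability at most $\exp(-R)$. We call this the \emph{light cone bound}. It controls the spread of $A(t)$ and of any disagreement between two processes.

The \emph{closed} process on a cube uses only the bonds inside it. The \emph{open} process at temperature $T$ also uses the marks with $\theta<\lambda$ on the bonds that join a site $x$ of the cube to the outside. Let $F$ be the one-site distribution function of $\mu_T$. An outgoing mark replaces $\eta_x$ by $\eta_x\wedge F^{-1}(\theta/\lambda)$, and an incoming mark replaces it by $\eta_x\vee F^{-1}(1-\theta/\lambda)$. The effect is to resample $\eta_x$ from $F$ at rate $\lambda$, which is reversible for $\mu_T$. These maps are nondecreasing in $\eta_x$ and in $T$, and $1$-Lipschitz in $\eta_x$. Unless stated otherwise, $\lambda$ and $T=T_0$ are the constants of the next lemma.

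\begin{lm}\label{RES}
There are constants $\lambda,T_0$ with the following property. Let $\eta$ be a process on a domain containing $B_{L+1}$, and let $\zeta$ be the open process on $B_L$ with the same initial energies there. Then $\eta\le\zeta$ on $B_L$ for as long as $\eta\le1$ on $B_{L+1}$.
\end{lm}

\begin{proof}
For $e,e'\le1$, (H2) gives $Q(e,e';e)\le C_0$ and $Q(e,e';y)\ge cs^{\gamma-a}y^a\ge c_0y^a$. Take $\lambda=2C_0$, and take $T_0$ so large that $F(2)\le1/2$ and $\lambda F(y)\le c_0y^a$ for all $y$. An incoming mark that acts on $\eta$ has $\theta\le\lambda/2$, so afterwards $\zeta_x\ge2\ge\eta_x$. After an outgoing mark, $\lambda F(\eta_x)\le\theta$ by \eqref{MAP}. In both cases the order is preserved.
\end{proof}

The main theorems follow from two estimates. Let $\varrho_h$ be a smooth mollifier of radius $h$.

\begin{thm}\label{HYD}
There is $\delta_0>0$ such that the following holds for every $\eps>0$. Let $\eta$ be the closed or open process on $B_L$, with $\eta(0)\le1$. Put $\pi_t=L^{-d}\sum_x\eta_x(L^2t)\delta_{x/L}$ and $h=L^{-10\delta_0}$, and let $u$ solve \eqref{PME} on $\R^d$ with $u_0=\varrho_h*\pi_0$. Then whp $|\langle\pi_t-u_t,G\rangle|\le L^{-\delta_0}$ for all $t\le L^{-\eps}$ and all $1$-Lipschitz $G$ supported in $[-\frac12,\frac12]^d$.
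\end{thm}

\begin{thm}\label{COOL}
Let $\eps>0$ be small enough. Let $\eta$ be the open process on $B_L$, with $\eta(0)\le1$ and $\rho_{B_L}(0)\le L^{-\eps}$. Then whp the energy at the origin at time $L^{2-\eps/d}$ is at most $1/2$.
\end{thm}

These are proved in Sections~\ref{BDD} and~\ref{SMALL}. For the rest of this section we assume them. We consider the process on $\Z^d$, with $\eta(0)$ supported in $B_N$ and total energy at most $N^d$. All parameters are polynomially bounded in $N$, and $L$ is at least a positive power of $N$.

The open process started from zero is stochastically increasing in time. Therefore Theorem~\ref{COOL}, Lemma~\ref{RES}, scaling and the Markov property show that the following implication holds whp, with $\tau=M^{-\gamma}L^{2-\eps/d}$.
\begin{itemize}
\item[(C)] Suppose that $\eta\le M$ on $B_{L+1}(x)\times[s,t]$. Suppose also that either $t-s=\tau$ and $\rho_{B_L(x)}(s)\le ML^{-\eps}$, or $t-s\le\tau$ and $\rho_{B_L(x)}(s)=0$. Then $\eta_x(t)\le M/2$.
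\end{itemize}

\begin{lm}\label{FREEZE}
Let $\sigma>0$ and $M^\gamma(t-s)\le N^{-\sigma}L^2$. Whp, if $B_{L\log^2N}(x)$ is empty at time $s$ and $\eta\le M$ there during $[s,t]$, then $\eta_x(t)=0$.
\end{lm}

\begin{proof}
Fix $p$, and take $\eps$ so small that $L^{\eps/d}\le N^\sigma$. Apply the second case of (C) $O(\log N)$ times, each time halving $M$ and shrinking the cube by $L+1$. This gives $\eta\le N^{-p}$ on $B_1(x)\times[s,t]$. A mark that can act on such energies occurs at $x$ with probability at most $CtN^{-p\gamma}$, and $p$ is arbitrary.
\end{proof}

\begin{lm}\label{APR}
Let $\sigma>0$ be small and $1\le M\le N^d$. Put $L_M=N^{1+\sigma}M^{-1/d}$ and $t_M=M^{-\gamma}L_M^2$. Whp, $\eta\le M$ during $[t_M,N^3]$, and $A(t_M)$ lies within distance $N^{2\sigma}L_M$ of $A(0)$.
\end{lm}

\begin{proof}
We descend through the levels $M'=2^jM$, starting from $M'\in[N^d,2N^d)$, where $\eta\le M'$ at all times. By conservation, every cube of radius $L_{M'}$ has density at most $M'N^{-\sigma d}$. If $\eta\le M'$ from time $t_{M'}$ on, the first case of (C) gives $\eta\le M'/2$ from time $t_{M'/2}$ on. By Lemma~\ref{FREEZE}, the heated set advances by at most $N^\sigma L_{M'}\log^2N$ during this stage. These distances form a geometric series.
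\end{proof}

We need the following classical facts on nonnegative solutions of \eqref{PME} whose initial value is a compactly supported measure of mass $|u_0|$. See \cite{Vz} for well-posedness, (P1), (P3) and (P4), see \cite{CMV} for (P2), and see the Harnack inequality of \cite{AC} for (P5).
\begin{itemize}
\item[(P1)] $\|u_t\|_\infty\le\min\{\|u_0\|_\infty\,,\,C|u_0|^{2\beta}t^{-d\beta}\}$.
\item[(P2)] The $W_2$ distance between two solutions of mass one is nonincreasing.
\item[(P3)] If $u_s=0$ on a ball of radius $r$, $u\le M$ there during $[s,t]$, and $M^\gamma(t-s)\le cr^2$, then $u_t=0$ on the concentric ball of radius $r/2$. If $|u_0|=1$, then $\supp u_t$ lies within $Ct^\beta$ of $\supp u_0$.
\item[(P4)] $\Delta u_t^\gamma\ge-C/t$, and $\supp u_t$ increases with $t$.
\item[(P5)] There is $t_1$ such that $u_{t_1}\ge c$ on $[-1,1]^d$ whenever $u_0$ is a probability measure on $[-1,1]^d$.
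\end{itemize}

\begin{proof}[Proof of Theorem~\ref{MAIN1}]
\emph{The profile.} Take $M=N^\omega$ with $\omega$ small, and put $\sigma=\omega/6d$, $r=N^{-\omega/2d}$ and $s=t_M/N^2$. Then $N^{2\sigma}L_M=rN$ and $sM^\gamma\le r^2$.

Let $\Box\subset\R^d$ be a cube of side $\sqrt r$, and let $\Box^+$ be the concentric cube of side $\sqrt r+2r$. Apply Lemma~\ref{APR} to the restriction of $\eta(0)$ to $N\Box$. By monotonicity, whp $\pi_t(\Box^+)\ge\pi_0(\Box)$ for all such cubes and all $t\le s$. Hence the averages of $\pi_t$ over translates of $\Box^+$ and of $\pi_0$ over translates of $\Box$ are probability densities within $C\sqrt r$ of each other in $L^1$. Their supports are bounded, so
\begin{equation}\label{LAYER}
W_2(\pi_t,\pi_0)\le Cr^{1/4}\qquad\text{for }t\le s\ .
\end{equation}

Put $L=N^{1+\omega}$. By Lemma~\ref{APR} at level $1$, the heated set stays in $B_{L/4}$ up to time $N^2(s+t_*)$, so $\eta$ agrees with the closed process on $B_L$. Apply Theorem~\ref{HYD} to $\eta/M$, from time $t_M$ on. The time needed, in the units of that theorem, is $t_*M^\gamma N^{-2\omega}\le t_*N^{-\omega}$. In the present units we obtain a solution $\tilde u\le CM$ with $\tilde u_0=\varrho_{hN^\omega}*\pi_s$. Its support stays bounded by (P3). If $\omega$ is small in terms of $\delta_0$, then $hN^\omega\le r$ and
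$$W_1(\pi_{s+t},\tilde u_t)\le CN^{(d+2)\omega}L^{-\delta_0}\le r\qquad\text{for }t\le t_*\ .$$
By \eqref{LAYER} and (P2), $W_2(\tilde u_t,u_t)\le Cr^{1/4}$. Testing \eqref{PME} with a $1$-Lipschitz function mollified at scale $r$ gives $W_1(\tilde u_t,\tilde u_{t'})\le Cr+CsM^\gamma/r\le Cr$ for $|t-t'|\le s$. Altogether, for some $\delta_1\in(0,1)$, whp
\begin{equation}\label{W1}
W_1(\pi_t,u_t)\le N^{-\delta_1}\qquad\text{for all }t\le t_*\ .
\end{equation}

\emph{The outer bound.} From now on $r=N^{-\delta}$, with $\delta$ much smaller than $\delta_1$. We claim that whp, for $t\le t_*N^2$,
\begin{equation}\label{OUT}
S_{B_{rN}(x)}(0)=0\quad\text{and}\quad\sup_{s\le t}S_{B_{rN}(x)}(s)\le N^{d-\delta_1/2}\qquad\Longrightarrow\qquad\eta_x(t)=0\ .
\end{equation}
Take $L=r^2N$. Under the hypothesis, the subcubes of radius $L$ have density at most $N^{-\delta_1/3}$ during $[0,t]$. Starting from $M=N^d$, apply (C) repeatedly, using its first case at times after $\tau$ and its second case at earlier times. After $O(\log N)$ steps, $\eta\le N^{-\delta_1/4}$ on $B_{rN/2}(x)\times[0,t]$. For $\delta$ small we have $N^{-\gamma\delta_1/4}\le r^6$, and Lemma~\ref{FREEZE} gives \eqref{OUT}.

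For each $x$, apply \eqref{OUT} at the last time at which $x/N$ has distance at least $3\sqrt d\,r$ from the support of $u$. Its hypothesis holds by \eqref{W1} and (P4). Hence $\supp\pi_t$ lies within $Cr$ of $\supp u_t$ for all $t\le t_*$.

\emph{The inner bound.} Let $z\in\supp u_t$. We must find a point of $\supp\pi_t$ within $2r$ of $z$, so we may assume that $z$ has distance at least $2r$ from $\supp u_0$. Let $\mathcal B$ be the ball of radius $r$ about $z$. By (P3), $u$ vanishes on $\mathcal B$ up to time $s_1=cr^{1/\beta}$. Suppose that $u_s(\mathcal B)\le r^{C_1}$ for all $s\le t$. By (P4) and the mean value inequality on balls of radius $r'=(r^3s_1)^{1/2}$, we have on the concentric half of $\mathcal B$, for $s\in[s_1,t]$,
$$u_s^\gamma\le C\big(r^{C_1}r'^{-d}\big)^\gamma+Cr'^2/s_1\le Cr^3\ ,$$
provided that $C_1$ is large. Then (P3) contradicts $z\in\supp u_t$. So $u_s(\mathcal B)>r^{C_1}$ for some $s\le t$. If $r^{C_1+1}>N^{-\delta_1}$, then \eqref{W1} shows that $\pi_s$ charges the ball of radius $2r$ about $z$, and hence so does $\pi_t$. Decreasing $\delta$ absorbs the constants.
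\end{proof}

One more lemma is needed to exclude isolated cold sites.

\begin{lm}\label{HIT}
If $l\ge1$, $\rho>0$ and $S_{B_l(x)}(0)\ge\rho\,l^d$, then $x\in A(Cl^2\rho^{-\gamma})$ with probability at least $c$.
\end{lm}

\begin{proof}
By monotonicity we may discard energy until the configuration is supported in $B_l(x)$ and has total energy $\rho l^d$. Put $l_1=l^{1-\delta/(2d+2)}$. By Theorem~\ref{MAIN1} with $N=l$, scaling and (P5), the cube $B_{l_1}(x)$ has energy at least $c\rho l_1^d$ at time $t_1l^2\rho^{-\gamma}$, with probability at least $1-C/l$. Iterate until the radius $l_j$ falls below a large constant $l_*$. At each step $l_{j+1}/l_j$ is at most a negative power of $l_*$. Hence the failure probabilities add up to at most $1/2$, and the times $t_1l_j^2(c^j\rho)^{-\gamma}$ add up to at most $Cl^2\rho^{-\gamma}$.

At the end, some site of $B_{l_*}(x)$ has energy at least $c'c^j\rho$. By (H2) and scaling, this energy alone heats $x$ within a further time $(c^j\rho)^{-\gamma}$ with probability bounded below.
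\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN2}]
For $N=2^k$, multiply the energies by $N^d/\mathsf E$. The macroscopic times $t\in[1,2^{1/\beta}]$ then correspond to the original times with $R=Nt^\beta\in[N,2N]$. By (P2), $W_2(u_t,\cU_t)\le C/N$. So \eqref{W1} holds, up to a factor $2$, with $\cU$ in place of $u$. This gives the statement on the profile, and \eqref{OUT} gives the outer inclusion.

Now let $|x|/N\le r_*t^\beta-r$, where $r=N^{-\delta}$ with $\delta$ small, and put $l=r^2N$. During the macroscopic interval $[t-cr,t]$ we have $\cU\ge cr^{1/\gamma}$ within distance $cr$ of $x/N$. By \eqref{W1}, whp $S_{B_l(x)}\ge c'r^{1/\gamma}l^d$ throughout this interval. Cut it into $cr^{-2}$ pieces of microscopic length $Cl^2/r$. By Lemma~\ref{HIT} and the Markov property, the probability that this lower bound holds and $x$ stays cold is at most $\exp(-cr^{-2})$. This gives the inner inclusion whp. The Borel--Cantelli lemma in $k$ completes the proof.
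\end{proof}

\section{Variance bounds}

Let $P_U$ be the conditional expectation given $S_U$ and the energies outside $U$. Define
$$\cD_{xy}(f)=E\big[(\eta_x+\eta_y)^\gamma(f-P_{\{x,y\}}f)^2\big]\ .$$
By (H2) and reversibility, $c\cD_b\le\cE_b\le C\cD_b$ for every bond $b$.

For a cube $\Lambda$, put $\cL_\Lambda=\sum_{b\subset\Lambda}\vartheta_b\cL_b$ and $\cE_\Lambda=\sum_{b\subset\Lambda}\vartheta_b\cE_b$, where $\vartheta_b=2^{-j}$ if $b$ lies in exactly $j$ faces of $\Lambda$. With these weights, $\cE_\Lambda$ is additive when $\Lambda$ is cut into subcubes that share their faces.

\begin{lm}\label{GAP}
For every finite set $U$, $\ E[\rho_U^\gamma(f-P_Uf)^2]\le C|U|^{-1}\sum_{x,y\in U}\cD_{xy}(f)$.
\end{lm}

\begin{proof}
By scaling it suffices to work on the simplex $\{\rho_U=1\}$, with $f$ of mean zero. For $a=1$ the inequality is then the main theorem of \cite{CPT}.

For general $a$, let $k=\lfloor a\rfloor$. Split each $\eta_x$ into $k$ parts of shape $1$ and a remainder $\xi_x=b_x\eta_x$ of shape $a-k$. The $b_x$ are independent Beta$(a-k,k)$ variables, or zero if $a=k$. Given $\xi$, the parts of shape $1$ are uniform on a simplex. Let $\bar\rho$ be their mean. An exchange between a part of $\eta_x$ and a part of $\eta_y$ leaves $P_{\{x,y\}}f$ unchanged. So the case $a=1$ gives
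\begin{equation}\label{SPLIT}
E[\bar\rho^{\,\gamma}\Var(f|\xi)]\le C|U|^{-1}\sum_{x,y}\cD_{xy}(f)\ .
\end{equation}
The reversible Markov operator $f\mapsto E[E[f|\xi]\,|\,\eta]$ keeps the fractions $b_x$ and redistributes the rest by an independent Dirichlet vector. With the same randomness for two configurations, it contracts their expected $\ell^1$ distance by the factor $2Eb_x=2(a-k)/a<1$. It therefore contracts Lipschitz constants, and hence has a spectral gap \cite{Ch}: $E\Var(f|\xi)\ge c\,Ef^2$.

Finally, $k\bar\rho$ is a convex combination of the $1-b_x$, so $E[\bar\rho^{\,-1/2}|\eta]\le C$. The event $\{\bar\rho\le\eps\}$ thus contributes at most $C\sqrt\eps\,Ef^2$ to $E\Var(f|\xi)$. Taking $\eps$ small, the left side of \eqref{SPLIT} is at least $c\,Ef^2$.
\end{proof}

To pass to nearest neighbors we move the larger of two energies, an idea from \cite{S15}. Join $x$ to $y$ by the path that changes the coordinates in order. Let $x'$ and $y'$ be the neighbors of $x$ and $y$ on it. Let $\mathsf C_{xy'}$ be the product of transpositions that carries $\eta_x$ along the path to $y'$. Put $\mathcal T_{xy'}(f)=E[\eta_x^\gamma(f\circ\mathsf C_{xy'}-f)^2]$, and define $\mathcal T_{yx'}$ with the reversed path.

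\begin{lm}\label{MOVE}
We have
$$\cD_{xy}\le C\big(\mathcal T_{xy'}+\mathcal T_{yx'}+\cE_{xx'}+\cE_{y'y}\big)\le C|x-y|\sum_{b\in{\rm path}}\cE_b\ .$$
In particular, $|\Lambda|^{-1}\sum_{x,y\in\Lambda}\cD_{xy}\le Cn^2\cE_\Lambda$ for a cube $\Lambda$ of side $n$.
\end{lm}

\begin{proof}
Let $s=\eta_x+\eta_y$ and $g=P_{\{x,y\}}(f\circ\mathsf C_{xy'})$. Since $\cD_{xy}(f\circ\mathsf C_{xy'})=\cD_{y'y}(f)$,
$$E[s^\gamma(f-g)^2\,;\,\eta_x\ge s/4]\le C(\mathcal T_{xy'}(f)+\cE_{y'y}(f))\ .$$
The symmetric bound holds on $\{\eta_y\ge s/4\}$, with a function $g'$. Both $g$ and $g'$ depend on $(\eta_x,\eta_y)$ only through $s$. The two events cover the space, and their intersection has a fixed positive probability given $s$. So $E[s^\gamma(g-g')^2]$ obeys the same bound, and the first inequality follows. For the second, telescope along the path: the transposition across $b$ changes $f$ by an amount whose square, weighted by the carried energy to the power $\gamma$, has mean at most $4\cD_b(f)$. Finally, each bond of $\Lambda$ lies on at most $Cn^{d+1}$ paths.
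\end{proof}

\begin{lm}\label{RARE}
Let $V$ depend on the energies in $U$, with $0\le V\le\Gamma\rho_U^\gamma$ and $P_UV\le\varpi$. Let $I$ be a set of sites $x$ such that $U+x$ lies in the cube $\Lambda$. Then
$$\sum_{x\in I}E[V^xf^2]\le2\varpi|I|\,Ef^2+C\,\Gamma\,|U|\,({\rm diam}\,U)^2\,\cE_\Lambda(f)\ .$$
The same holds with $\mu_T$ in place of $\mu_1$.
\end{lm}

\begin{proof}
Use $f^2\le2(P_{U+x}f)^2+2(f-P_{U+x}f)^2$, apply Lemmas~\ref{GAP} and~\ref{MOVE}, and sum over $x$. Both lemmas are invariant under scaling.
\end{proof}

For a function $f$ of one energy, put $\|f\|_*^2=E[(1+\eta_0)^\gamma f(\eta_0)^2]$.

\begin{lm}\label{TWO}
Let $F=F(\eta_x,\eta_z)$ and $f=E[F|\eta_x]$. Then $\|f-Ef\|_*^2\le C(\cD_{xz}(F)+\|F-f\|^2)$.
\end{lm}

\begin{proof}
Assume that $Ef=0$. Comparing $F$ with its transpose gives
$$c\|f\|^2\le E[(f(\eta_x)-f(\eta_z))^2\,;\,\eta_z\ge1]\le C(\cD_{xz}(F)+\|F-f\|^2)\ .$$
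So $\|F\|^2$ obeys the required bound. Write $P=P_{\{x,z\}}$ and $s=\eta_x+\eta_z$, and let $g=g(\eta_x)$ with $\|g\|=1$. Then
$$E[\eta_x^{\gamma/2}gf]=E[\eta_x^{\gamma/2}g(F-PF)]+E[P(\eta_x^{\gamma/2}g)F]\le\cD_{xz}(F)^{1/2}+\big\|s^{\gamma/2}P|g|\big\|\,\|F\|\ .$$
Since $a\ge1$, the density of $\eta_z/s$ is bounded, so $s^\gamma P\exp(-\eta_z/2)\le C$. By Cauchy--Schwarz, $s^\gamma(P|g|)^2\le CP(g^2\exp(\eta_z/2))$, which has bounded mean. Take the supremum over $g$.
\end{proof}

\section{The current decomposition}

In this section we show that the current equals a multiple of the gradient of $\eta^m$, plus a time derivative, plus a polynomially small remainder.

Let $\Lambda$ be a translate of $\{0,\dots,n\}^d$, with $n$ a power of $2$. Put $\ell=\sum_{x\in\Lambda}x_1\eta_x$, where coordinates are measured from the center of $\Lambda$. Call $\phi\in L^2$ \emph{interior} if $\cE_\Lambda(\phi)<\infty$ and $\phi$ does not depend on the energies on the faces of $\Lambda$. Lemma~\ref{TWO} with $z$ on a face, Lemma~\ref{MOVE} and the Efron--Stein inequality give
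\begin{equation}\label{DIRP}
\Var\phi\le Cn^C\cE_\Lambda(\phi)\qquad\text{for interior }\phi\ .
\end{equation}
So there is a unique interior $\phi_\Lambda$ of mean zero that minimizes $\cE_\Lambda(\ell+\phi)$. Call the minimum $n^d\kappa_n$.

For the dual problem, put $\chi={\rm Cov}(\eta_0,\eta_0^m)=mE\eta_0^m$ and
$$H_\Lambda^i=\sum_{b=\{x,x+\be_i\}\subset\Lambda}\vartheta_b\,(\eta_{x+\be_i}^m-\eta_x^m)\ .$$
This sum telescopes to a difference between two opposite faces. Hence $E[H_\Lambda^i\phi]=0$ for interior $\phi$, and $E[H^1_\Lambda\ell]=\chi n^d$. By Lemmas~\ref{GAP} and~\ref{MOVE}, there is a unique $\psi_\Lambda$ with $-\cL_\Lambda\psi_\Lambda=H^1_\Lambda/\chi$ and $P_\Lambda\psi_\Lambda=0$. It is homogeneous of degree one. Define $\kappa_n^*>0$ by $\cE_\Lambda(\psi_\Lambda)=n^d/\kappa_n^*$. For interior $\phi$ and real $k$,
\begin{equation}\label{EXP}
\cE_\Lambda(\ell+\phi-k\psi_\Lambda)=\cE_\Lambda(\ell+\phi)+n^d\big(k^2/\kappa_n^*-2k\big)\ .
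\end{equation}
The minimum over $\phi$ and $k$ is $n^dJ_n$, where $J_n=\kappa_n-\kappa_n^*\ge0$.

Now let $\Lambda$ have side $L=Kn$, and cut it into $K^d$ blocks $B$ of side $n$. The function $\sum_B\phi_B$ is interior for $\Lambda$, and $H^1_\Lambda=\sum_BH_B^1$. Expanding the squares gives
\begin{equation}\label{SUB}
\sum_B\cE_B(\phi_B-\phi_\Lambda)=L^d(\kappa_n-\kappa_L)\ ,\qquad\sum_B\cE_B(\psi_B-\psi_\Lambda)=L^d\Big(\frac1{\kappa_n^*}-\frac1{\kappa_L^*}\Big)\ .
\end{equation}
Thus $\kappa_n$ decreases, $\kappa_n^*$ increases, and both stay in $[\kappa_1^*,\kappa_1]\subset(0,\infty)$.

We shall show that $J_n$ is controlled by $J_n-J_L$. Assume that $K\ge8$ and $n$ is large. In the estimates below, constants do not depend on $K$ or $n$. Put
$$v=\ell+\phi_\Lambda-\kappa_n^*\psi_\Lambda\ ,\qquad\bar v=v\one_{\{\rho_\Lambda\ge a/2\}}\ ,\qquad\Upsilon=L^d\big(J_n-J_L+J_n/K\big)\ ,$$
and define $v_B$ like $v$, with $B$ in place of $\Lambda$. By uniqueness, these functions are odd under the reflection of their cubes in the first coordinate. We have $\cE_B(v_B)=n^dJ_n$ and
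\begin{equation}\label{SLOPE}
E[H_B^iv_B]=0\qquad\text{for all }i\ ,
\end{equation}
by the definition of $\kappa_n^*$ when $i=1$, and by oddness otherwise.

The indicator in $\bar v$ is conserved by the bonds of $\Lambda$. It vanishes only on $\{S_{\Lambda\setminus B}<a|\Lambda|/2\}$, an event of probability at most $C/K$ that is independent of $v_B$. Therefore \eqref{SUB} gives
\begin{equation}\label{LOC}
\sum_B\cE_B(v-v_B)+\sum_B\cE_B(\bar v-v_B)\le C\Upsilon\ ,\qquad\cE_\Lambda(\bar v)\le CL^dJ_n\le CK\Upsilon\ .
\end{equation}

\begin{lm}\label{FLAT}
Let $\mathcal N=|\Lambda|^{-1}\sum_{x,y\in\Lambda}\cD_{xy}(\bar v)$. Then $\|\bar v\|^2\le C\mathcal N\le CL^2\Upsilon$.
\end{lm}

\begin{proof}
Oddness gives $P_\Lambda\bar v=0$, so the first inequality follows from Lemma~\ref{GAP}. Define functions of one energy by $f_x(\eta_x)=E[\bar v|\eta_x]$, and put $\alpha_x=E[\eta_x^m\bar v]$. We reduce $\mathcal N$ first to the $f_x$ and then to the $\alpha_x$.

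\emph{Step 1.} Carry the energy $\xi=\eta_x$ along a straight segment from $x$ to $y$, and let $Y$ be the resulting change of $\bar v$. Then $E[Y|\xi]=f_y(\xi)-f_x(\xi)$. Cut the segment into pieces that lie in consecutive blocks $B_1,B_2,\dots$ of a row. Let $X_j$ be the change of $v_{B_j}$ while $\xi$ crosses the $j$th piece. Telescoping as in Lemma~\ref{MOVE} gives
$$E[\xi^\gamma X_j^2]\le Cn\sum_{b\in\text{piece }j}\cE_b(v_{B_j})\ ,\qquad E\Big[\xi^\gamma\Big(Y-\sum_jX_j\Big)^2\Big]\le CL\sum_j\sum_{b\in\text{piece }j}\cE_b(\bar v-v_{B_j})\ .$$
Each $X_j$ depends only on $\xi$ and the original energies in $B_j$. Given $\xi$, the variables $X_j$ and $X_{j'}$ are therefore independent when $|j-j'|\ge2$, and $\Var(\sum_jX_j|\xi)\le3\sum_jE[X_j^2|\xi]$. This bounds $E[\xi^\gamma Y^2]$.

Insert this bound in the first inequality of Lemma~\ref{MOVE}. Each path consists of at most $d$ segments. Each bond is used by at most $CL^{d+1}$ paths, and each site is an endpoint of at most $CL^d$ of their segments. Using \eqref{LOC} and $nL\cdot L^dJ_n\le L^2\Upsilon$, we obtain
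\begin{equation}\label{ST1}
\mathcal N\le CL^2\Upsilon+C\sum_x\|f_x\|_*^2\ .
\end{equation}

\emph{Step 2.} Fix a block $B$, and let $w_B$ be the conditional expectation of $\bar v$ given the energies in $B$. We claim that
\begin{equation}\label{ST2}
\sum_{x\in B}\|f_x\|_*^2\le C\Big(n^2\cE_B(\bar v)+n^{-d}\|w_B\|^2+\sum_{x\in B}\alpha_x^2\Big)\ .
\end{equation}
Apply Lemma~\ref{TWO} to $E[\bar v|\eta_x,\eta_z]=f_x(\eta_x)+f_z(\eta_z)+f_{xz}$, average over $z\in B\setminus\{x\}$, and sum over $x$. The $f_{xz}$ are orthogonal components of $w_B$. In view of Lemma~\ref{MOVE}, it therefore suffices to prove \eqref{ST2} with $\|\cdot\|$ in place of $\|\cdot\|_*$.

Let $\Psi=\sum_{x\in B}f_x(\eta_x)$. Choose $k$ so that $\Psi'=\Psi-k\sum_{x\in B}(\eta_x^m-E\eta_0^m)$ is orthogonal to $S_B$. Then $|k|\le Cn^{-d/2}\|\Psi\|$ and $\|\Psi'\|\le C\|\Psi\|$, and
$$\sum_{x\in B}\|f_x\|^2=\|\Psi\|^2=E[\Psi w_B]=k\sum_{x\in B}\alpha_x+E[\Psi'(w_B-P_Bw_B)]+E[w_BP_B\Psi']\ .$$
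The first term is at most $C\|\Psi\|(\sum_B\alpha_x^2)^{1/2}$.

For the second term, write $\Psi'=\sum_xg_x(\eta_x)$. On $\{\rho_B<a/2\}$ use $\Psi'^2\le|B|\sum_xg_x^2$ and $S_B\ge S_{B\setminus\{x\}}$. By independence and the exponential lower tail of $S_{B\setminus\{x\}}$, we get $E[\rho_B^{-\gamma}\Psi'^2]\le C\|\Psi'\|^2$. By Lemmas~\ref{GAP} and~\ref{MOVE}, the second term is then at most $C\|\Psi\|\,n\,\cE_B(\bar v)^{1/2}$.

For the third term, $P_B\Psi'=|B|P_B[\bar g(\eta_x)]$, where the average $\bar g$ of the $g_x$ is orthogonal to affine functions. The operator $P_B$ maps the normalized Laguerre polynomial of degree $j$ in $\eta_x$ to a multiple of the one in $S_B$, of squared norm $\prod_{i<j}(a+i)/(a|B|+i)$. This is at most $C|B|^{-2}$ for $j\ge2$. Hence $\|P_B\Psi'\|^2\le C\|\bar g\|^2\le Cn^{-d}\|\Psi\|^2$, and \eqref{ST2} follows.

\emph{Step 3.} For a bond $b=\{x,y\}$ and any $f$, we have $|E[(\eta_x^m-\eta_y^m)f]|^2\le C\cE_b(f)$, because $P_b(\eta_x^m-\eta_y^m)=0$. In particular $|\alpha_x-\alpha_y|^2\le C\cE_b(\bar v)$. Let $\alpha_B$ be the mean of $\alpha$ over $B$. By the discrete Poincar\'e and trace inequalities, $\sum_{x\in B}|\alpha_x-\alpha_B|^2\le Cn^2\cE_B(\bar v)$, and the $\vartheta$-weighted mean of $\alpha$ over a face of $B$ differs from $\alpha_B$ by at most $C(n^{2-d}\cE_B(\bar v))^{1/2}$.

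By \eqref{SLOPE}, the means over two opposite faces differ by $n^{1-d}E[H_B^i(\bar v-v_B)]$, which is at most $C(n^{2-d}\cE_B(\bar v-v_B))^{1/2}$ in absolute value. So for two blocks in the same row,
$$n^d|\alpha_B-\alpha_{B'}|^2\le Cn^2\Big(\cE_B(\bar v)+\cE_{B'}(\bar v)+K\sum_{B''\in\text{row}}\cE_{B''}(\bar v-v_{B''})\Big)\ .$$
Any two blocks are joined by $d$ moves along rows, and $\sum_x\alpha_x=0$ by oddness. Averaging over pairs of blocks and using \eqref{LOC} gives $\sum_x\alpha_x^2\le CL^2\Upsilon$.

The blocks fall into $2^d$ families of disjoint ones, so $\sum_B\|w_B\|^2\le2^d\|\bar v\|^2\le C\mathcal N$. Now \eqref{ST1} and \eqref{ST2} give $\mathcal N\le CL^2\Upsilon+Cn^{-d}\mathcal N$. The last term is absorbed for large $n$.
\end{proof}

\begin{lm}\label{DECAY}
$J_n\le Cn^{-c}$.
\end{lm}

\begin{proof}
We approximate $v$ by an interior function. Fix a small $\eps$, let $K\ge1/\eps$, and put $W=\eps L$. Let $\Lambda_k$ be the set of sites at distance at least $k$ from the faces of $\Lambda$. Let $g_k$ be the conditional expectation of $\bar v$ given the energies in $\Lambda_k$, and put $\tilde v=W^{-1}\sum_{W<k\le2W}g_k$.

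If $B\subset\Lambda_{2W}$, Jensen's inequality gives $\cE_B(\tilde v-v_B)\le\cE_B(\bar v-v_B)$. The other blocks form a fraction at most $C\eps$ of all blocks. A bond $b$ crosses the boundary of $\Lambda_k$ for at most one $k=k(b)$, so
$$\cE_b(\tilde v)\le2\cE_b(\bar v)+2W^{-2}\cE_b(g_{k(b)})\ ,$$
where the last term is absent if $b$ crosses none of the boundaries in question.

Let $x$ be the inner endpoint of a crossing bond. For $z\in\Lambda\setminus\Lambda_W$, let $g_k^z$ be the conditional expectation of $\bar v$ given the energies in $\Lambda_k\cup\{z\}$. Apply Lemma~\ref{TWO} to $g_k^z$, with all energies but $\eta_x,\eta_z$ fixed. Since $g_k$ does not depend on the outer endpoint of $b$, this gives
$$\cE_b(g_k)\le C\big(\cD_{xz}(\bar v)+\|g_k^z-g_k\|^2\big)\ .$$
The $g_k^z-g_k$ are orthogonal components of $\bar v$ as $z$ varies. Average over the $c\eps L^d$ or more choices of $z$, and sum over the at most $C\eps L^d$ crossing bonds. By Lemma~\ref{FLAT}, the crossing terms contribute at most $CW^{-2}(\eps^{-1}\mathcal N+\|\bar v\|^2)\le C\eps^{-3}\Upsilon$.

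Since $\tilde v$ is interior, it is orthogonal to $v$ for the form $\cE_\Lambda$. By \eqref{EXP} and \eqref{LOC},
$$L^dJ_L\le\cE_\Lambda(v)\le\cE_\Lambda(v-\tilde v)\le C\eps L^dJ_n+C\eps^{-3}\Upsilon\ .$$
Choose $\eps$ small, and then fix $K$ large. We get $J_{Kn}\le\frac12J_n+C(J_n-J_{Kn})$ for all large $n$. So $J_{Kn}\le(1-c)J_n$, and the lemma follows because $J_n$ is monotone.
\end{proof}

\begin{thm}\label{CUR}
The sequences $\kappa_n$ and $\kappa_n^*$ converge to the constant $\kappa$ of \eqref{GK}. Moreover, there are $\delta_2>0$ and an integer $j_0$ with the following property. On a cube $\Lambda$ whose side $R$ is a positive power of $2^{j_0}$, there is an interior function $\phi$, homogeneous of degree one, such that
$$|\phi|\le R^C\rho_\Lambda\qquad\text{and}\qquad\cE_\Lambda(\ell+\phi-\kappa\psi_\Lambda)\le CR^{d-\delta_2}\ .$$
\end{thm}

\begin{proof}
Let $B$ have side $n\ge2$, and let $\phi'$ be $\phi_B$ truncated at $\pm M$. Truncation decreases $\cE_B(\phi_B)$. It changes the cross term with $\ell$ by at most $2\|\cL_B\ell\|_{L^4}\|\phi_B\|^{3/2}M^{-1/2}$. By \eqref{DIRP}, we may take $M=n^C$ so that $\cE_B(\ell+\phi')\le n^d\kappa_n+1$. The choice $f=n^{-d}\phi'$ in \eqref{GK} and convexity give $\kappa\le\lim\kappa_n$. Conversely, the sum of the interior translates of a local $f$ is a trial function for $\kappa_n$, so $\lim\kappa_n\le\kappa$. Hence $\kappa_n$ and $\kappa_n^*$ are within $Cn^{-c}$ of $\kappa$.

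Next we make the trial function depend smoothly on the temperature. Let $k$ be a probability density on $[1,1+n^{-d-1}]$, smooth on $\R$, with $|k|+|k'|\le n^C$. Put
$$\Phi_B(T,\eta)=\int y\,\phi'(\eta/y)\,k(y/T)\,\frac{\dd y}{T}\ .$$
This is homogeneous of degree one in $(T,\eta)$, with $|\Phi_B|\le n^CT$ and $|\partial_T\Phi_B|\le n^C$. For $y\ge1$, the density of $\mu_1$ with respect to $\mu_y$ on $B$ is at most $y^{a|B|}$. Scaling and convexity therefore give
$$\cE_B(\ell+\Phi_B(1,\cdot))\le(1+C/n)\,\cE_B(\ell+\phi')\le n^d(\kappa+Cn^{-c})\ .$$

Cut $\Lambda$, of side $R=n^{j_0}$, into blocks of side $n$. Let $a\hat T$ be the mean energy of the sites not on the faces of $\Lambda$, and set $\phi=\sum_B\Phi_B(\hat T,\eta)$. Consider the difference $\phi-\sum_B\Phi_B(1,\eta)$. An exchange that conserves $\hat T$ changes it by at most $n^C|\hat T-1|$, and $\|\hat T-1\|_{L^4}\le CR^{-d/2}$. An exchange across one of the $O(R^{d-1})$ other bonds $b$ changes it by at most an additional $n^CS_b$. So the Dirichlet form of the difference is at most $n^CR^{d-1}$. For $j_0$ large we get $\cE_\Lambda(\ell+\phi)\le R^d(\kappa+Cn^{-c})$. Now use \eqref{EXP} with $k=\kappa$.
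\end{proof}

\section{Bounds for bounded initial energies}\label{BDD}

We use the Feynman--Kac bound \cite[Appendix 1]{KL}: for a stationary reversible process with Dirichlet form $\cE$ and a bounded function $V$,
\begin{equation}\label{FK}
\log\mathbb E\exp\int_0^tV\,\dd s\ \le\ t\sup_{\|f\|=1}\big\{E[Vf^2]-\cE(f)\big\}\ .
\end{equation}
The next lemma is a maximum principle.

\begin{lm}\label{MAX}
There is a constant $C_1$ with the following property. Let $\eta$ be the closed or open process on $B_L$, with $\eta(0)\le1$. Let $\zeta$ be the stationary process of the same type at a temperature $T\ge\log^{C_1}L$. Then whp $\eta(t)\le\zeta(t)$ for all $t\ge1$, and $\eta(t)\lesssim1$ for all $t\le L^3$.
\end{lm}

\begin{proof}
By monotonicity in $T$ we may take $T=\log^{C_1}L$. By stationarity, whp up to time $L^3$ we have $\zeta\le T\log^2L$, and $\zeta$ has density at least $T/2$ in every cube $U$ of side $\log^2L$. Put $M=\log^4L$ and $t_0=T^{-\gamma}\log^{2d+6}L$.

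If $C_1$ is large, the expected number of marks with $\theta\le CM$ on a given bond before time $t_0$ is at most $1/\log L$. Whp, each connected cluster of such marks contains at most $\log L$ of them, and each boundary mark adds at most $\log^2L$ to $\eta$. These marks cannot raise an energy to $M$, and no other mark acts before they do. Hence $\eta\le M$ during $[0,t_0]$. It remains to show that $\eta(t_0)\le\zeta(t_0)$ whp, since the order then persists.

Suppose that $\eta_x(t_0)>\zeta_x(t_0)$. A mark can produce such a violation only if there was one on its bond just before. So the violation can be traced back to time $0$, along marks with $\theta\le CT^\gamma\log^2L$. By the light cone bound, whp this path stays in $B_R(x)$, where $R=\log^{2d+9}L$. Thus at every time in $[0,t_0]$, some site of $B_R(x)$ has $\zeta\le M$.

Let $V$ be the indicator of $\{\min_U\zeta\le M,\ \rho_U\ge T/2\}$. Let $\bar V$ be the sum of its translates over the cubes in $B_L$ that meet $B_R(x)$. We have shown that a violation forces $\int_0^{t_0}\bar V\dd s\ge t_0$. Now $V\le CT^{-\gamma}\rho_U^\gamma$ and $P_UV\le C|U|M/T$. For $C_1$ large, Lemma~\ref{RARE} gives, under $\mu_T$,
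$$E[\bar Vf^2]\le\tfrac12Ef^2+CT^{-\gamma}(\log L)^{2d+4}\,\cE(f)\ .$$
By \eqref{FK}, the event $\int_0^{t_0}\bar V\dd s\ge t_0$ has probability at most $\exp(-c\log^2L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{HYD}]
Add to $\eta(0)$ an independent sample of $\mu_{1/L}$. The new process dominates the old one, and the sum of their differences does not increase. So whp $\pi_t$ changes by a measure of mass $\lesssim1/L$, and it suffices to treat the new process. Since $a\ge1$, its initial law has density at most $\exp(CL^d\log L)$ with respect to $\mu_{T_0}$. Thus an event whose probability in equilibrium is at most $\exp(-L^d\log^2L)$ fails whp. By Lemma~\ref{MAX}, whp $\eta\le M$ up to time $L^2$, for some $M\lesssim1$. We work on this event.

\emph{Step 1: the current.} Let $\Lambda$ be the cube of Theorem~\ref{CUR}, centered at the origin, with $R$ of the order of a small power of $L$. Let $\phi_i$ and $v_i$ be the functions $\phi$ and $\ell+\phi-\kappa\psi_\Lambda$ for the direction $\be_i$. For $b=\{x,x+\be_i\}$, let $j_b=\cL_b\eta_{x+\be_i}$ be the current. Then
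$$\Theta_i:=\cL_\Lambda v_i=\sum_{b=\{x,x+\be_i\}\subset\Lambda}\vartheta_b\Big(j_b+\frac\kappa\chi(\eta_{x+\be_i}^m-\eta_x^m)\Big)+\cL\phi_i\ ,$$
where $\cL$ is the full generator. Here $\cL_\Lambda\phi_i=\cL\phi_i$ because $\phi_i$ is interior.

Consider the simplex $\{\rho_\Lambda=\rho\}$ with $\rho\le M$. There $|\Theta_i|\le R^C\rho^m$, and the gap of $\cL_\Lambda$ is at least $c\rho^\gamma R^{-2}$. By homogeneity and the independence of $S_\Lambda$ from $\eta/S_\Lambda$, the Dirichlet form of $v_i$ there is at most $C\rho^{2+\gamma}R^{d-\delta_2}$. Write a normalized function on the simplex as $f=\bar f+g$, with $\bar f$ its mean. For $|k|\le L^{-1/2}$,
\begin{equation}\label{PERT}
kE[\Theta_if^2]-\cE_\Lambda(f)\le2|k|\,\cE_\Lambda(v_i)^{1/2}\cE_\Lambda(g)^{1/2}+|k|R^C\rho^m\|g\|^2-\cE_\Lambda(g)\lesssim k^2R^{d-\delta_2}\ ,
\end{equation}
since the middle term is at most $\frac12\cE_\Lambda(g)$.

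Fix $z\in\Omega=[-\frac34,\frac34]^d$, and let $G=\varrho_h(z-\cdot)$. Put
$$X=\frac1{LR^d}\sum_{x,i}\partial_iG(x/L)\,(\Theta_i\one_{\{\rho_\Lambda\le M\}})^x\ ,\qquad F=\frac1{LR^d}\sum_{x,i}\partial_iG(x/L)\,\phi_i^x\ .$$
The full Dirichlet form dominates $R^{-d}\sum_x\cE_{\Lambda+x}$. Apply \eqref{FK} to $\pm R^{\delta_2/2}X/\|\nabla G\|_\infty$ and use \eqref{PERT} in each cube. For $t\le L^2$ the right side of \eqref{FK} is $\lesssim L^d$. Hence whp $|\int_0^tX\dd s|\lesssim h^{-C}R^{-\delta_2/2}L^d$.

The weights $R^{-d}\vartheta_b$ in each direction sum to one and are symmetric about the origin. Taylor expansion and summation by parts give
$$\Big|\,\cL\Big(\sum_xG(x/L)\eta_x+F\Big)-X-\frac{\kappa}{\chi L^2}\sum_x\Delta G(x/L)\eta_x^m\Big|\lesssim h^{-C}R^2L^{d-3}\ .$$
Also $|F|\lesssim h^{-C}R^CL^{d-1}$. The associated martingale, stopped when $\eta$ exceeds $M$, has jumps $\lesssim h^{-C}R^C/L$ at total rate $\lesssim L^d$. By Freedman's inequality it is whp $\lesssim h^{-C}R^CL^{d/2}$ up to time $L^2$.

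Fix the exponent of $R$ so that $R^C\le L^{1/4}$, and then take $\delta_0$ small. Put
$$w_t=\varrho_h*\pi_t\ ,\qquad g_t(z)=\frac\kappa{\chi L^d}\sum_x\varrho_h(z-x/L)\,\eta_x^m(L^2t)\ .$$
Using a polynomial grid in $z$ and $t$, we conclude that whp
\begin{equation}\label{WEAK}
\Big|w_t-u_0-\int_0^t\Delta g_s\,\dd s\Big|\le h\qquad\text{on }\Omega\times[0,1]\ .
\end{equation}

\emph{Step 2: local equilibrium.} Let $\Box$ be a cube with about $1/h$ sites. For a shift $y$ with $|y|\le2hL$ such that $\Box$ and $\Box+y$ are disjoint, let $U$ be their union, and put
$$V=\Big|\frac\kappa{\chi|\Box|}\sum_{x\in\Box}\eta_x^m-D\rho_{\Box+y}^m\Big|\,\one_{\{\max_U\eta\le M\}}\ .$$
Then $V\lesssim\rho_U^\gamma$. Since $Da^m=\kappa E\eta_0^m/\chi$, homogeneity and a variance bound give $P_UV\lesssim h^{1/2}$. By Lemma~\ref{RARE} and \eqref{FK}, whp
$$\int_0^{L^2}\sum_xV^x\,\dd s\lesssim L^{d+2}h^{1/2}+h^{-1}(hL)^2L^d\lesssim L^{d+2}h^{1/2}\ .$$
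Thus the $m$th roots of the two terms in $V$ differ by $\lesssim h^{1/2m}\le h^{1/4}$ on average. Average the position of the second cube against $\varrho_h$, raise to the power $m$, and then average the position of the first cube. Overlapping pairs, and the extra smoothing by $\Box$, are negligible because $|\Box|\ll h^2L$. We obtain
\begin{equation}\label{LE}
\int_0^1\!\!\int_\Omega|g-Dw^m|\lesssim h^{1/4}\ .
\end{equation}

\emph{Step 3: stability.} We localize Oleinik's uniqueness argument \cite{Vz}. Put $Z_t=\int_0^t(g_s-Du_s^m)\dd s$. By \eqref{WEAK}, $|w-u-\Delta Z|\le h$ on $\Omega$. Since $w,u,g\lesssim1$, both $Z$ and $\Delta Z$ are $\lesssim1$ in absolute value on $\Omega$. Hence $\int|\nabla Z|^2\lesssim1$ over $[-\frac23,\frac23]^d$.

Let $0\le\varphi\le1$ be a Lipschitz function supported in that cube and equal to $1$ on $[-\frac12,\frac12]^d$. Put $Y(t)=\int\varphi^n|\nabla Z_t|^2$, where $n$ is a large constant. Then
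$$\tfrac12Y'=-\int\varphi^n\Delta Z\,\partial_tZ-n\int\varphi^{n-1}\nabla\varphi\cdot\nabla Z\,\partial_tZ\ .$$
By \eqref{LE}, the first term equals $-D\int\varphi^n(w-u)(w^m-u^m)$, up to an error whose time integral is $\lesssim h^{1/4}$. In the second term use Young's inequality, \eqref{LE} and $(w^m-u^m)^2\lesssim(w-u)(w^m-u^m)$. This gives
$$Y(t)\lesssim h^{1/4}+\int_0^t\!\!\int\varphi^{n-2}|\nabla Z|^2\lesssim h^{1/4}+L^{-\eps(n-2)/4}+L^{\eps/2}\int_0^tY(s)\,\dd s\ ,$$
where we have split according to whether $\varphi\le L^{-\eps/4}$. Take $n$ large in terms of $\eps$. Gronwall's inequality yields $Y(t)\lesssim h^{1/4}$ for $t\le L^{-\eps}$. For $G$ as in the theorem, $|\langle\pi_t-u_t,G\rangle|\lesssim h+Y(t)^{1/2}\lesssim h^{1/8}$, which is less than $L^{-\delta_0}$ by a power of $L$.
\end{proof}

\section{Improved bound for small density}\label{SMALL}

Theorem~\ref{HYD} does not see a few hot sites in a cold region. To remove them, we first carry the small density down to a much smaller scale. We then show that the number of hot sites can be divided by a power of $L$, and that this can be repeated as often as we like.

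\begin{lm}\label{DOWN}
There is $c_0\in(0,1)$ such that the following holds for all small $\eps>0$. Let $\eta$ be a closed or open process on a cube containing $B_{L+1}$. Suppose that whp $\eta\lesssim1$ on $B_{L+1}\times[0,L^2]$ and $\rho_{B_L}(0)\lesssim L^{-\eps}$. Then for each $t$ within a constant factor of $L^{2-\eps/d}$, whp $\rho_{B_{L^{1/4}}}(t)\lesssim L^{-c_0\eps}$.
\end{lm}

\begin{proof}
Choose $0<\sigma\le\delta_0/(2d+2)$ such that $(1-\sigma)^n=1/4$ for some integer $n$, and let $\eps\le\sigma$. Divide the energies by their logarithmic bound and compare with the open process on $B_L$, by Lemma~\ref{RES}. Apply Theorem~\ref{HYD} with a tent function of width comparable to $L^{-\sigma}$. With $L_1=L^{1-\sigma}$, (P1) gives
$$\rho_{B_{L_1}}(t)\lesssim(L^{-\eps})^{2\beta}(L^{-\eps/d})^{-d\beta}+L^{\sigma(d+1)-\delta_0}\lesssim L_1^{-\beta\eps}\ .$$
Repeat with $(L_1,\beta\eps)$ in place of $(L,\eps)$, for $n$ steps in all. The later steps take a total time $O(L_1^2)=o(L^{2-\eps/d})$, so the duration of the first can be chosen to make the last one end at $t$.
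\end{proof}

From now on $l=(L/4)^{1/4}$ and $c_1=c_0/4$.

\begin{lm}\label{ROUND}
Let $\eps>0$ be small and $k=l^{-\eps}$. There is an interval $I\subset[0,l^2]$ with the following property. Let $\eta$ be the closed process on $B_L$, started from a deterministic $\eta(0)\lesssim1$ with $S_{B_l(x)}(0)\le k^{2d+2}l^d$ for all $x$. Let $n$ be the number of sites with $\eta_x(0)>k$. If $t$ is uniform on $I$ and independent of $\eta$, then for every $p$,
$$\mathbb E\,\#\{x\in B_{L/2}:\eta_x(t)>k^{c_1}\}\le n/l+O(L^{-p})\ .$$
\end{lm}

\begin{proof}
The idea is to dominate $\eta$ by a process whose relative entropy is proportional to $n$, and not to the volume.

Let $\zeta$ be the stationary closed process at temperature $T=k^{1/2}$, and let $t_0=k^{-\gamma}$. By Lemma~\ref{MAX} and scaling, whp the process started from $\eta(0)\wedge k$ lies below $\zeta$ at time $t_0$. The same lemma gives $\eta\le M$ for some $M\lesssim1$. Let $\mathcal H$ be the set of sites within distance $k^{-2}$ of a site with $\eta_x(0)>k$. By the light cone bound, the processes started from $\eta(0)$ and $\eta(0)\wedge k$ agree outside $\mathcal H$ at time $t_0$. So whp
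$$\eta(t_0)\le\zeta(t_0)+M\one_{\mathcal H}\ .$$

Let $\xi$ be the closed process started from the right side, with its clock reset to zero. Then whp $\eta(t_0+s)\le\xi(s)$ for all $s$. Let $f_s$ be the density of $\xi(s)$ with respect to $\mu_T$. The set $\mathcal H$ is deterministic and $a\ge1$, so $f_0\le\exp(M|\mathcal H|/T)$. The entropy production inequality \cite[Appendix 1]{KL} gives, for the Dirichlet form under $\mu_T$,
\begin{equation}\label{ENT}
\int_0^\infty\cE(\sqrt{f_s})\,\dd s\le M|\mathcal H|/T\lesssim nk^{-2d-1}\ .
\end{equation}

A cube of radius $2l$ contains at most $Ck^{2d+1}l^d$ sites with $\eta_x(0)>k$. So $\mathcal H$ fills a fraction at most $Ck$ of any cube of radius $l$, and whp $\xi(0)$ has density $\lesssim k^{1/2}$ in all of them. Also $\xi\lesssim1$, by Lemma~\ref{MAX}. Put $\tau=l^{2-\eps/2d}$ and $l'=l^{1/4}$. By Lemma~\ref{DOWN} at scale $l$, for $s\in[\tau,2\tau]$ and $x\in B_{L/2}$, whp $\xi(s)$ has density $\lesssim k^{2c_1}$ in $B_{l'}(x)$.

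Let $\Box$ be a cube of side $\log^2L$, placed uniformly at random in $B_{l'}\setminus\{0\}$. Put $U=\{0\}\cup\Box$, and let $V$ be the indicator of $\{\xi_0>k^{c_1},\ \xi_0\ge S_U/2\}$. Under the density bound just proved, Markov's inequality shows that $\xi_x(s)>k^{c_1}$ implies $V^x=1$ for at least half of the choices of $\Box$. Moreover $V\lesssim k^{-1}\rho_U^\gamma$ and $P_UV\le\exp(-c|U|)$. Lemma~\ref{RARE} with $f=\sqrt{f_s}$ gives
$$\mathbb E\,\#\{x\in B_{L/2}:\xi_x(s)>k^{c_1}\}\lesssim k^{-1}l'^2\,\cE(\sqrt{f_s})+O(L^{-p})\ .$$
Average over $s\in[\tau,2\tau]$ and use \eqref{ENT}. The first term becomes $\lesssim nk^{-2d-2}l^{1/2}/\tau$, and is therefore at most $n/l$ for small $\eps$. Take $I=t_0+[\tau,2\tau]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{COOL}]
Put $\tau=L^{2-\eps/d}$. By Lemma~\ref{MAX}, and Lemma~\ref{DOWN} applied to cubes of radius $L/4$, whp
$$\eta(t)\lesssim1\quad\text{and}\quad\rho_{B_l(x)}(t)\lesssim L^{-c_0\eps}\qquad\text{for all }x\in B_{L/2}\,,\ t\in[\tau/2,\tau]\ .$$
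Let $k_0$ be a small negative power of $l$ with $k_0^{2d+3}\ge L^{-c_0\eps}$, and put $k_{j+1}=k_j^{c_1}$. Fix an integer $p$, and let $J=4(d+p)$ and $t_0=\tau-Jl^2$. Let the increments $t_{j+1}-t_j$ be independent and uniform on the intervals that Lemma~\ref{ROUND} provides for $k_j$. Put $\Lambda_j=B_{L/4-jl^3}$, and let $n_j$ be the number of $x\in\Lambda_j$ with $\eta_x(t_j)>k_j$.

Whp the restriction of $\eta(t_j)$ to $\Lambda_j$ satisfies the hypotheses of Lemma~\ref{ROUND}. By the light cone bound, the closed process started from this restriction agrees with $\eta$ on $\Lambda_{j+1}$ for a time $Jl^2$. Hence
$$\mathbb En_{j+1}\le\mathbb En_j/l+O(L^{-p})\ .$$
Since $n_0\le CL^d$, we have $n_J=0$ with probability $1-O(L^{-p})$. On this event $\eta(t_J)\le k_J$ on $\Lambda_J$, and $0\le\tau-t_J\le Jl^2$. Lemma~\ref{MAX} and the light cone bound show that the energy at the origin at time $\tau$ is $\lesssim k_J$. As $k_J$ is a negative power of $L$, this energy is less than $1/2$ for large $L$.
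\end{proof}

This completes the proofs of Theorems~\ref{MAIN1} and~\ref{MAIN2}.

\section{The billiard kernels}\label{BIL}

Let $\mathbf K$ and $\mathbf E$ be the complete elliptic integrals, as functions of the modulus. Up to constant factors, the kernels of Gaspard and Gilbert for confined discs \cite{GG08} and confined spheres \cite{GG09}, also displayed in \cite{S16}, are
$$q_2(e,e';w)=\frac1{\sqrt{w\vee e'}}\,\mathbf K\bigg(\sqrt{\frac{w\wedge e'}{w\vee e'}}\bigg)\ ,\qquad q_3(e,e';w)=\frac1{\sqrt e}\Big(1\wedge\frac w{e'}\Big)^{1/2}\ .$$

\begin{thm}
The kernels $q_2$ and $q_3$ satisfy (H1)--(H3) with $\gamma=1/2$, and with $a=1$ and $a=3/2$ respectively.
\end{thm}

\begin{proof}
Both kernels are homogeneous of degree $-1/2$. The functions $q_2$ and $\sqrt{ee'}\,q_3=\sqrt{w\wedge e'}$ are symmetric functions of $(w,e')$ alone, which gives (H1). The lower bounds in (H2) follow from $q_2\ge s^{-1/2}$ and $q_3\ge\sqrt w/s$.

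For $q_3$, we have $Q=\frac23y^{3/2}(ee')^{-1/2}$ if $y\le e'$, and $Q=(y-e'/3)/\sqrt e$ if $y\ge e'$. This is at most $\sqrt e$, and it decreases in $e$ and $e'$. The second part of (H3) requires $(\partial_y+\partial_e)Q\ge0$ and $(\partial_y+\partial_{e'})Q\ge0$. Both follow directly from these formulas, since $y\le e$.

For $q_2$, the function $Q$ does not depend on $e$. If $y\le e'$, its integrand decreases in $e'$. If $y\ge e'$, then $Q=2\sqrt y\,\mathbf E(k)$ with $k^2=e'/y$. This also decreases in $e'$, and it gives the upper bound in (H2). Finally, Euler's relation gives
$$e'(\partial_y+\partial_{e'})Q=\tfrac12Q+(e'-y)\,\partial_yQ\ .$$
This is nonnegative for $y<e'$. For $y>e'$ it equals $\sqrt y\,\big(\mathbf E(k)-(1-k^2)\mathbf K(k)\big)\ge0$.
\end{proof}

Thus, on a lattice of any dimension $d$, both Gaspard--Gilbert processes conduct heat with conductivity $\kappa\sqrt T$. In both, a point source heats a Euclidean ball whose radius grows like $t^{2/(d+4)}$.

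\end{document}
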